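# The Popov–Pommerening conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Popov and Pommerening conjectured that a unipotent subgroup of a reductive group $G$ which is normalised by a maximal torus has finitely generated invariants on every affine $G$-variety. We give a commutative counterexample in $SL_{10}$ over every field. In characteristic zero we give counterexamples in all simply connected simple groups of rank at least 9, and in types $B_8$, $C_5,\dots,C_8$, $E_7$ and $E_8$. We also show that the conjecture fails for almost all such subgroups of $SL_n$.

## 1. Introduction

A unipotent subgroup $H$ of a reductive group $G$ is a *Grosshans subgroup* if $k[G]^H$ is finitely generated. By the transfer principle, this is equivalent to finite generation of $k[X]^H$ for every affine $G$-variety $X$ [G3, §9]. Call $H$ *regular* if it is connected and normalised by a maximal torus $T$. The following conjecture dates from the late 1970s; see [Be] for its history.

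**Conjecture (Popov, Pommerening).** *Every regular unipotent subgroup of a reductive group is a Grosshans subgroup.*

The conjecture has been proved in the following cases.

- A maximal unipotent subgroup $U$ (Hadžiev), and unipotent radicals of parabolic subgroups (Hochschild–Mostow, Grosshans [G1]).
- Subgroups of $U$ whose missing roots are linearly independent (Grosshans [G2]), and the cases covered by Knop's theorem on complexity one [Kn].
- Groups $G$ of type $A_r$ with $r\le4$, $B_2$ and $G_2$ (Tan; see [Ta], [Be]).
- Classes of subgroups of $SL_n$ treated by Pommerening [Po] and A'Campo-Neuen, and the Borel-regular classes in classical groups treated by Bérczi [Be].

The counterexamples to Hilbert's fourteenth problem of Nagata, Mukai, Totaro [To] and Tevelev [Te] use subgroups that are not regular.

For the derived group $U'$ of $U$, Panyushev [Pa] proved more in characteristic zero. Write $k[G/U]=\bigoplus_\lambda V(\lambda)$ and consider the monoid
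$$\Gamma(H)=\{(\lambda,\mu):\ \mu\text{ is a $T$-weight of }V(\lambda)^H\}.$$
Then $k[G/U]^{U'}$ is a polynomial ring and $\Gamma(U')$ is free of rank $2\operatorname{rk}G$. The conjecture predicts that $k[G/U]^H$, and hence $\Gamma(H)$, is finitely generated for every regular $H$. We show that both predictions fail. Put
$$H_n=\left\{\begin{pmatrix}I_n&A\\0&I_n\end{pmatrix}:\ A_{11}=\dots=A_{nn}=0\right\}\subset SL_{2n}.$$
This group is isomorphic to $\mathbb G_a^{n^2-n}$ and is normalised by the diagonal torus.

**Theorem A.**

1. *Over every field, $k[SL_{10}]^{H_5}$ is not finitely generated. Even the monoid $\Gamma(H_5)$ is not finitely generated.*
2. *In characteristic zero, $H_n$ is a Grosshans subgroup of $SL_{2n}$ if and only if $n\le4$.*

**Theorem B.** *Over an algebraically closed field of characteristic zero, every simply connected simple group of type*
$$A_r\ (r\ge9),\qquad B_r\ (r\ge8),\qquad C_r\ (r\ge5),\qquad D_r\ (r\ge9),\qquad E_7,\qquad E_8$$
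*contains a regular unipotent subgroup that is not Grosshans.*

**Theorem C.** *Over every field, $SL_n$ has at least $2^{\lfloor n^2/4\rfloor}$ connected unipotent subgroups normalised by the diagonal torus. At most $2^{O(n^{19/10}\log n)}$ of them are Grosshans.*

Theorem B and Tan's results leave out finitely many types: $A_5,\dots,A_8$, $B_3,\dots,B_7$, $C_3$, $C_4$, $D_4,\dots,D_8$, $E_6$ and $F_4$. We do not decide these.

**Method.** We identify a retract of $k[G/U]^H$ with the invariant ring of an explicit $\mathbb G_a$-action. Passing to a generic fibre turns this into a section ring over a complete curve. There we find a nef line bundle that is not semiample.

The obstructions on curves are classical. Non-torsion line bundles on elliptic curves go back to Rees and Zariski; compare Totaro's use of Mordell–Weil groups [To]. Infinite unitary monodromy underlies Mumford's ruled surface, and was recently applied to invariants of $\mathbb G_a^2$ by Tevelev [Te]. Non-split extensions on elliptic curves underlie a well-known example of Serre. For generic fibres and Cox rings, see [LU].

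## 2. Reduction to an action of $\mathbb G_a$

Invariants commute with field extension, and field extension does not affect finite generation. We therefore take $k$ algebraically closed, with $k=\overline{\mathbb Q}$ in characteristic zero. Positive characteristic is allowed only in type $A$.

Fix an algebraically closed field $\Omega\supset k$ of infinite transcendence degree, with $\Omega=\mathbb C$ in characteristic zero. A *generic point* of an irreducible $k$-variety is an $\Omega$-point lying on no proper closed $k$-subvariety. We write $\widehat{Gr}(2,W)\subset\Lambda^2W$ for the cone of decomposable bivectors.

### 2.1. The subgroups $H_\Psi$

Let $G$ be simple and simply connected, with opposite Borel subgroups $TU$ and $B^-=TU^-$ and root subgroups $x_\beta(t)$. For dominant $\lambda$ set
$$V(\lambda)=\{f\in k[G]:\ f(gb)=\lambda(b)^{-1}f(g)\text{ for }b\in B^-\},\qquad R=\bigoplus_\lambda V(\lambda)=k[G/U^-].$$
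A rational $G$-algebra is finitely generated if and only if its algebra of $U^-$-invariants is [G3, §16]. Hence $H$ is Grosshans if and only if $R^H$ is finitely generated.

Fix a simple root $\alpha$. Let $N\subset U$ be the unipotent radical of the corresponding maximal parabolic subgroup, and $M$ the derived group of its Levi subgroup. Then $M$ is simply connected and $U=NU_M$, where $U_M=U\cap M$. Define $V_M(\lambda)\subset k[M]$ in the same way as $V(\lambda)$, using the restriction of $\lambda$.

The *level* of a root is its coefficient at $\alpha$. Let $N_2\subset N$ be generated by the root subgroups of level at least 2. Then $\mathfrak v=N/N_2$ is an $M$-module, with a basis $e_\beta$ indexed by the roots of level 1 and with lowest weight vector $e_\alpha$.

For a set $\Psi$ of roots of level 1, let $\pi:\mathfrak v\to W=k^\Psi$ be the coordinate projection. Put
$$H=H_\Psi=\ker\bigl(N\to\mathfrak v\xrightarrow{\ \pi\ }W\bigr).$$
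This is a regular unipotent subgroup of $G$.

**Proposition 2.1.** *There are identifications, compatible with multiplication,*
$$V(\lambda)^H=\bigl\{f\in V_M(\lambda)\otimes k[W]:\ \deg_t f\bigl(m,\,w+t\pi(me_\alpha)\bigr)\le\langle\lambda,\alpha^\vee\rangle\ \text{ for all }m\in M,\ w\in W\bigr\}.$$

*Proof.* Restriction to $U$ identifies $V(\lambda)$ with the space of $f\in k[U]$ such that
$$\deg_t f(ux_\beta(t))\le\langle\lambda,\beta^\vee\rangle\quad\text{for all $u\in U$ and all simple $\beta$.}\tag{1}$$
This is Zhelobenko's description of $V(\lambda)$. To see it, note that the union of the big cell of $G/B^-$ and the cell $Us_\beta B^-/B^-$ is the product of an affine space and $\mathbb P^1$. Here $t$ is a coordinate on $\mathbb P^1$, and the line bundle of $\lambda$ is the pullback of $\mathcal O(\langle\lambda,\beta^\vee\rangle)$. These open sets cover $G/B^-$ outside codimension two, which gives (1).

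The map $nm\mapsto(m,\pi(n))$ identifies $H\backslash U$ with $U_M\times W$. For $\beta\ne\alpha$, right multiplication by $x_\beta(t)$ affects only $m$. The corresponding conditions (1) therefore say that $f\in V_M(\lambda)\otimes k[W]$.

Since $nm\,x_\alpha(t)=n\,(mx_\alpha(t)m^{-1})\,m$, right multiplication by $x_\alpha(t)$ sends $(m,w)$ to $(m,w+t\pi(me_\alpha))$. This gives the stated condition for $m\in U_M$. It extends to all $m\in M$, because $B^-\cap M$ only rescales $e_\alpha$ and the big cell is dense. ∎

**Corollary 2.2.** *Let $Q\supset B^-\cap M$ be a parabolic subgroup of $M$ stabilising the line $ke_\alpha$. Put $Y=M/(Q,Q)$, and let $\varphi:Y\to W$ be induced by $m\mapsto\pi(me_\alpha)$. Let $\mathbb G_a$ act on $Y\times W$ by*
$$t\cdot(y,w)=(y,\,w+t\varphi(y)).$$
*Then $\mathcal O(Y\times W)^{\mathbb G_a}$ is the sum of the $V(\lambda)^H$ over a face of the dominant cone. If $H$ is Grosshans, this algebra is finitely generated.*

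*Proof.* The ring $\mathcal O(Y)$ is the sum of the $V_M(\lambda)$ for which $\lambda$ extends to a character of $Q$. Apply Proposition 2.1 to these weights, with $\langle\lambda,\alpha^\vee\rangle=0$. The sum over a face is a retract of $R^H$. ∎

We may enlarge $Y$ to a normal variety in which its complement has codimension at least two. This does not change the ring.

### 2.2. Three lemmas

**Lemma 2.3.** *Let $\mathbb G_a$ act on a variety $X$, and let $\Phi:X\to S$ be an invariant morphism to an irreducible affine variety. If $s$ is a generic point of $S$, then*
$$\mathcal O(\Phi^{-1}(s))^{\mathbb G_a}=\mathcal O(X)^{\mathbb G_a}\otimes_{k[S]}\Omega.$$
*In particular, finite generation passes from $\mathcal O(X)^{\mathbb G_a}$ to the left-hand side.*

*Proof.* The field $\Omega$ is flat over $k[S]$. Global sections, computed from a finite affine cover, and invariants are both kernels of $k[S]$-linear maps. ∎

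The lemma also applies to quasi-affine $S$, after embedding $S$ as a dense open subset of an affine variety.

**Lemma 2.4.** *Let $\mathbb G_a$ act on $Y\times W$ as above. Let $0\ne\omega\in\widehat{Gr}(2,W)$ correspond to the two-dimensional subspace $\ell\subset W$. Then the scheme $\{(y,w):\varphi(y)\wedge w=\omega\}$ is a $\mathbb G_a$-torsor over $\varphi^{-1}(\ell\setminus0)$.*

*Proof.* The scheme $\{(v,w)\in W^2:v\wedge w=\omega\}$ is isomorphic to $SL_2$. Its first projection is a $\mathbb G_a$-torsor over $\ell\setminus0$. Pull this back by $\varphi$. ∎

**Lemma 2.5.** *Let $L_1,L_2$ be line bundles on an irreducible projective variety, with some $L_1^aL_2^b$ ample. If $\bigoplus_{a,b\in\mathbb Z}H^0(L_1^aL_2^b)$ is finitely generated, then every nef bundle $L_1^aL_2^b$ is semiample.*

*Proof.* Fix finitely many homogeneous generators and a point $p$. The degrees in which some section is nonzero at $p$ form a monoid. It is generated by the degrees of those generators that are nonzero at $p$.

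The cone it spans in $\mathbb Q^2$ is therefore closed. This cone contains the ample degrees, and hence the nef degrees. So the stable base locus of a nef $L_1^aL_2^b$ is empty. ∎

## 3. Types $A_9$, $B_8$ and $D_9$

### 3.1. A curve in $\mathbb P^2\times\mathbb P^2$

A *net* is a three-dimensional space of forms or sections.

**Lemma 3.1.** *Let $C\subset\mathbb P^2\times\mathbb P^2$ be cut out by a generic net of bilinear forms. Then $H^0(C,\mathcal O(a,b))\ne0$ if and only if $a+b>0$ or $a=b=0$.*

*Proof.* By Bertini's theorem and adjunction, $C$ is a smooth connected curve of genus one. The degree of $\mathcal O(a,b)$ on $C$ is $3(a+b)$. It therefore suffices to show that $H^0(C,\mathcal O(n,-n))=0$ for $n\ne0$. By semicontinuity, it is enough to do this for one complete intersection curve of the same type.

Choose $\tau\in\Omega^*$ not a root of unity, and define $C_0$ by
$$x_1y_2=x_2y_1,\qquad x_2y_3=x_3y_2,\qquad x_3y_1=\tau x_1y_3.$$
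As a linear system in $y$, this has determinant $(1-\tau)x_1x_2x_3$ and rank at least two for every $x\neq0$. So the first projection identifies $C_0$ with the triangle $x_1x_2x_3=0$.

On the sides $x_3=0$, $x_1=0$ and $x_2=0$, the bundle $\mathcal O(1,-1)$ is trivialised respectively by
$$\frac{x_1}{y_1}=\frac{x_2}{y_2},\qquad\frac{x_2}{y_2}=\frac{x_3}{y_3},\qquad\frac{x_3}{y_3}=\tau\frac{x_1}{y_1}.$$
A section of $\mathcal O(n,-n)$ is thus given by three constants. Matching at the vertices forces them to be equal to one constant $c$ with $c=\tau^nc$. Hence $c=0$. ∎

### 3.2. The counterexamples

Let $G$ have type $A_9$, $B_8$ or $D_9$, and take $\alpha=\alpha_5$ in Bourbaki's numbering. Then $M=SL_5\times M_2$ and $\mathfrak v=k^5\otimes V_2$, where
$$(M_2,V_2)=(SL_5,k^5),\quad(\mathrm{Spin}_7,k^7),\quad(\mathrm{Spin}_8,k^8)$$
respectively. Choose weight coordinates $x_i$ on $k^5$ and $y_j$ on $V_2$. In the orthogonal cases, number them so that the invariant quadratic form is
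$$q=y_1y_5+y_2y_6+y_3y_7+y_4^2,\qquad\text{respectively}\qquad q=y_1y_6+y_2y_7+y_3y_8+y_4y_5.$$
Choose $\Psi$ so that
$$\pi(x\otimes y)=(x_1y_1,\dots,x_5y_5)\in W=k^5.$$
In type $A_9$ the group $H_\Psi$ is $H_5$.

Let $M/Q_0$ be the flag variety of pairs $(\Pi_1,\Pi_2)$ of three-dimensional subspaces $\Pi_1\subset k^5$ and $\Pi_2\subset V_2$. In the orthogonal cases we require $\Pi_2$ to be isotropic.

**Lemma 3.2.** *Let $(\Pi_1,\Pi_2,\ell)$ be a generic point of $M/Q_0\times Gr(2,W)$.*

1. *We have $\pi(x\otimes y)\ne0$ for all nonzero $x\in\Pi_1$ and $y\in\Pi_2$.*
2. *In suitable bases of $\Pi_1,\Pi_2$, the equations $\pi(x\otimes y)\in\ell$ form a generic net of bilinear forms.*

*Proof.* We first claim that five general linear forms $y_1,\dots,y_5$ on $k^3$ are, after rescaling, the first five coordinates of an embedding $k^3\to V_2$ with admissible image $\Pi_2$.

In type $A$ this is clear. In type $D$, the forms $y_1,y_2,y_3$ are a basis, so we can solve $q=0$ for linear forms $y_6,y_7,y_8$. In type $B$, rescale $y_5$ so that $y_1y_5+y_4^2$ lies in the ideal $(y_2,y_3)$, and then solve for $y_6,y_7$. The corresponding claim for the $x_i$ is clear.

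It follows that any three of the $x_i$ are independent on the generic $\Pi_1$, and any three of $y_1,\dots,y_5$ are independent on the generic $\Pi_2$. So at most four of the five products $x_iy_i$ vanish at $(x,y)$. This proves (1).

A general $\mathbb P^4$ in the $\mathbb P^8$ of bilinear forms meets the Segre variety of rank-one forms in a finite reduced scheme, by Bertini's theorem. This scheme spans the $\mathbb P^4$, because the Segre variety is arithmetically Cohen–Macaulay. Thus a general five-dimensional space of bilinear forms is spanned by five products of linear forms.

A general net lies in a general five-dimensional space. By the claim, the rational map sending $(\Pi_1,\Pi_2,\ell)$, together with bases of the $\Pi_i$, to its net is therefore dominant. This proves (2). ∎

**Proposition 3.3.** *The group $H_\Psi$ is not Grosshans, and $\Gamma(H_\Psi)$ is not finitely generated.*

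*Proof.* Let $S=M/(Q_0,Q_0)$, a quasi-affine variety. Let $Y\to S$ be the vector bundle with fibre $\Pi_1\times\Pi_2$. Write $e_\alpha=x^0\otimes y^0$, take $Q_0\supset B^-\cap M$, and let $Q\subset Q_0$ be the stabiliser of the lines $kx^0$ and $ky^0$.

The open subset of $Y$ where $x\ne0$ and $y\ne0$ is $M/(Q,Q)$. Its complement has codimension three. So Corollary 2.2 applies to
$$\mathcal A=\mathcal O(Y\times W)^{\mathbb G_a},\qquad\varphi(s,x,y)=\pi(x\otimes y).$$

Apply Lemma 2.3 to the invariant morphism
$$\Phi:Y\times W\to S\times\widehat{Gr}(2,W),\qquad(s,x,y,w)\mapsto\bigl(s,\ \pi(x\otimes y)\wedge w\bigr).$$
By Lemma 2.4, its generic fibre is a $\mathbb G_a$-torsor over
$$\{(x,y)\in\Pi_1\times\Pi_2:\ \pi(x\otimes y)\in\ell\setminus0\}.$$
By Lemma 3.2, this is the natural $\mathbb G_m^2$-torsor over the whole of a curve $C$ as in Lemma 3.1. The base change of $\mathcal A$ is therefore
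$$\bigoplus_{a,b\in\mathbb Z}H^0(C,\mathcal O(a,b)).\tag{2}$$

The degrees occurring in (2) form the monoid
$$\Sigma=\{(a,b)\in\mathbb Z^2:\ a+b>0\}\cup\{(0,0)\}.$$
Each of the infinitely many elements with $a+b=1$ is indecomposable in $\Sigma$. So (2) is not finitely generated. Hence $\mathcal A$ is not finitely generated, and $H_\Psi$ is not Grosshans.

For the second assertion, grade $\mathcal A$ by $(\deg_x-\deg_w,\ \deg_y-\deg_w)$. Functions pulled back by $\Phi$ have degree zero, and this grading induces that of (2). Since $\mathcal A$ is a domain and $\Phi$ is dominant, the degrees occurring in $\mathcal A$ also form $\Sigma$.

On the $\mu$-weight space of $V(\lambda)^H$, the degrees $\deg_x$ and $\deg_y$ are the coefficients of $\lambda$ at the two neighbours of $\alpha$. The degree $\deg_w$ is the coefficient of $\alpha$ in $\lambda-\mu$. Thus a face of $\Gamma(H_\Psi)$ maps homomorphically onto $\Sigma$, and $\Gamma(H_\Psi)$ is not finitely generated. ∎

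This proves Theorem A(1) and disproves the conjecture.

## 4. Type $C_5$

In this section and the next, $\Omega=\mathbb C$. We use two facts about bundles on a smooth complex projective curve [La, §6.4]: symmetric and exterior powers of semistable bundles are semistable, and semistable bundles of degree zero are nef.

Let $G=Sp_{10}$ and let $\alpha$ be the long simple root. Then $M=SL_5$ and $\mathfrak v=S^2k^5$. Let $\Psi$ consist of the five long roots of $N$. Thus $H_\Psi$ is the group of symmetric $5\times5$ matrices with zero diagonal, inside the Siegel unipotent radical.

**Proposition 4.1.** *This group is not Grosshans.*

*Proof.* Suppose that it is. Apply Corollary 2.2 with
$$Y=\{(x,\xi)\in(k^5\setminus0)\times(k^5)^*:\ \xi(x)=0\},\qquad\varphi(x,\xi)=(x_1^2,\dots,x_5^2).$$
For a generic $\ell\in Gr(2,W)$, let $C\subset\mathbb P^4$ be the curve $(x_1^2,\dots,x_5^2)\in\ell$. Put $\mathcal Q=\mathcal O_C^5/\mathcal O_C(-1)$. Lemmas 2.3 and 2.4, applied to $\varphi\wedge w$, show that
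$$\bigoplus_{m\ge0,\ n\in\mathbb Z}H^0(C,S^m\mathcal Q\otimes\mathcal O(n))$$
is finitely generated.

The curve $C$ is a smooth intersection of three quadrics, so it is a canonically embedded curve of genus 5. For a non-hyperelliptic curve, the kernel of $H^0(K)\otimes\mathcal O\to K$ is stable [PR]. Here this kernel is $\mathcal Q^*$. So $\mathcal Q$ is stable of rank 4, with determinant $\mathcal O(1)$.

On the bundle $\mathbb P(\mathcal Q)$ of one-dimensional quotients, the line bundle $\mathcal N=\mathcal O_{\mathbb P(\mathcal Q)}(4)\otimes\mathcal O_C(-1)$ is therefore nef. By Lemma 2.5 it is semiample.

*The monodromy is finite.* By the Narasimhan–Seshadri theorem [NS], $\mathbb P(\mathcal Q)$ has a unique flat holomorphic connection with projective unitary monodromy. The bundles $S^{4m}\mathcal Q\otimes\mathcal O(-m)$ are the associated flat unitary bundles, and their holomorphic sections are flat.

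Semiampleness thus gives monodromy-invariant forms on a fibre $\mathbb P^3$ with no common zero. These define a finite morphism from $\mathbb P^3$ which is invariant under the monodromy group. Hence that group is finite.

*Five reflections.* The sign changes $\{\pm1\}^5/\pm1$ act on $C$ and on $\mathbb P(\mathcal Q)$. By uniqueness they preserve the connection. The quotient of $C$ is the projective line of $\ell$, with five branch points given by $x_i=0$.

The monodromy therefore extends to a homomorphism with finite image from the orbifold fundamental group:
$$\langle\gamma_1,\dots,\gamma_5\mid\gamma_i^2=\gamma_1\cdots\gamma_5=1\rangle\longrightarrow PGL_4(\mathbb C).$$
At a point with $x_i=0$, the $i$-th sign change acts on $\mathbb C^5/\mathbb Cx$ as a reflection, with eigenvalues $-1,1,1,1$. So the images of the $\gamma_i$ lift to reflections $r_i\in GL_4(\mathbb C)$ with
$$r_1r_2r_3r_4r_5=\zeta I.$$
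Taking determinants gives $\zeta^4=-1$. The $r_i$ generate a finite group, since its projective image is finite and all its determinants are $\pm1$.

*No such finite group exists.* After applying an automorphism of $\mathbb C$, we may assume that $\zeta=e^{\pi i/4}$. Choose an invariant Hermitian inner product.

Three reflections of $\mathbb C^4$ have a common nonzero fixed vector. Hence $r_1r_2=\zeta r_5r_4r_3$ has the eigenvalue $\zeta$. It also fixes a two-dimensional subspace pointwise and has determinant 1. So its eigenvalues are $1,1,\zeta,\zeta^{-1}$. The same holds for $r_3r_4=\zeta r_2r_1r_5$.

Each of the unitary maps $g=\zeta^{-1}I,\ r_1r_2,\ r_3r_4$ therefore satisfies $\operatorname{Re}\langle gv,v\rangle\ge\cos(\pi/4)$ for all unit vectors $v$. That is, each moves every point of the unit sphere through an angle of at most $\pi/4$. Their product is $r_5$, which thus moves every point through at most $3\pi/4$. But $r_5$ sends some unit vector to its negative, a contradiction. ∎

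## 5. Type $E_7$

Let $G$ have type $E_7$ and take $\alpha=\alpha_5$. Then $M=SL_5\times SL_3$ and $\mathfrak v=\Lambda^2k^5\otimes k^3$. In Plücker coordinates $p_{ab}$ on $\Lambda^2k^5$, define three projections $\pi_i:\Lambda^2k^5\to W_i$ by
$$\pi_1=(p_{12},p_{23},p_{34},p_{45}),\qquad\pi_2=(p_{13},p_{15},p_{24},p_{25}),\qquad\pi_3=(p_{14},p_{15},p_{35}).$$
Let $\Psi$ be the set of eleven roots for which
$$\pi(z\otimes x)=\bigl(x_1\pi_1(z),\ x_2\pi_2(z),\ x_3\pi_3(z)\bigr).$$

**Proposition 5.1.** *The group $H_\Psi$ is not Grosshans.*

*Proof.* Suppose that it is. Apply Corollary 2.2 with $Y=\widehat{Gr}(2,k^5)\times k^3$. Then apply Lemma 2.3 to the invariant morphism
$$(z,x,w_1,w_2,w_3)\longmapsto\bigl(\pi_i(z)\wedge w_i\bigr)_i\in\prod_i\widehat{Gr}(2,W_i).$$
Let $(\omega_i)$ be a generic point, with corresponding subspaces $\ell_i$, and let $F$ be the fibre over it. Then $\mathcal O(F)^{\mathbb G_a}$ is finitely generated. Put
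$$C=\{[z]\in Gr(2,5):\ \pi_i(z)\in\ell_i\text{ for }i=1,2,3\}.$$
This is a section of the six-dimensional Grassmannian by $2+2+1=5$ hyperplanes.

**Step 1: no $\pi_i$ vanishes at a point of $C$.** A nonzero vector of $\ell_i$ has at most one zero coordinate. We combine this with the Plücker relations $p_{ab}p_{cd}-p_{ac}p_{bd}+p_{ad}p_{bc}=0$.

- If $\pi_2=0$, then $p_{15}=0$ and $p_{14}p_{35}=0$, so $\pi_3=0$. Then $p_{12}p_{34}=p_{23}p_{45}=0$, so $\pi_1=0$. Thus $z=0$, which is excluded.
- If $\pi_3=0$, then $p_{15}=0$ and $p_{13}p_{25}=0$. So $\pi_2=0$, and we are in the first case.
- If $\pi_1=0$, then $p_{13}p_{24}=p_{13}p_{25}=p_{24}p_{35}=0$ and $p_{14}p_{25}=p_{15}p_{24}$. Since $\pi_2\ne0$, we get $p_{13}=0$ and then $p_{35}=0$. Now $(p_{24}:p_{25})$ is determined by $\ell_2$, and $(p_{14}:p_{15})$ by $\ell_3$. These ratios differ by genericity, a contradiction.

So $C$ is the preimage of a generic product of lines under the morphism $([\pi_1],[\pi_2],[\pi_3])$, defined on an open subset of $Gr(2,5)$. By Kleiman's transversality theorem, $C$ is a smooth curve. Being a linear section, it is connected, of degree 5 and genus one.

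The coordinates of $\pi_i$ span a base-point-free pencil $\Lambda_i\subset H^0(C,\mathcal O(1))$. Since the Grassmannian is arithmetically Cohen–Macaulay, $H^0(C,\mathcal O(1))$ is the space of linear forms modulo the five equations. Hence
$$H^0(C,\mathcal O(1))=\Lambda_1\oplus(\Lambda_2+\Lambda_3),\qquad\Lambda_2\cap\Lambda_3=\langle p_{15}\rangle.$$

**Step 2: the ring $\mathcal O(F)^{\mathbb G_a}$.** Identify $\ell_i$ with $\Lambda_i$ by sending $w_i$ to the linear form $z\mapsto(\pi_i(z)\wedge w_i)/\omega_i$. Let
$$\mathcal K\subset(\Lambda_1\oplus\Lambda_2\oplus\Lambda_3)\otimes\mathcal O_C$$
be the rank 4 bundle of triples whose three images in $\mathcal O(1)$ agree. For $z\ne0$ in the cone over $C$, the common value at $z$ is a linear form $\varepsilon_z$ on the fibre $\mathcal K_z$.

Put $u=(x_i\pi_i(z))_i$. The fibre of $F$ over $z$ consists of the pairs $u,w\in\mathcal K_z$ with $\varepsilon_z(u)=0$ and $\varepsilon_z(w)=1$. The action is $w\mapsto w+tu$.

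In a suitable local frame, $u=(u^1,u^2,u^3,0)$ and $w=(w^1,w^2,w^3,1)$. By the first fundamental theorem for $SL_2$, the invariants are generated by the $u^i$ and the $u^iw^j-u^jw^i$. These are the Plücker coordinates of $u\wedge w$. Writing $\mathcal G\to C$ for the Grassmann bundle of two-dimensional subspaces of $\mathcal K$, we obtain
$$\mathcal O(F)^{\mathbb G_a}=\bigoplus_{m,n\in\mathbb Z}H^0\bigl(\mathcal G,\mathcal O_{\mathcal G}(m)\otimes\mathcal O_C(n)\bigr).\tag{3}$$

**Step 3: $\mathcal K$ is a self-extension of a stable bundle.** Let $\mathcal E$ be the dual tautological bundle of rank 2. It has sections $v_1,\dots,v_5$ with $v_a\wedge v_b=p_{ab}$ and
$$p_{ab}v_c-p_{ac}v_b+p_{bc}v_a=0.\tag{4}$$
By Bott's theorem, $H^j(Gr(2,5),\mathcal E(n))=0$ for $0<j<6$ and all $n$. The Koszul complex then shows that the $v_c$ form a basis of $H^0(C,\mathcal E)$, and that the $p_{ab}v_c$ span $H^0(C,\mathcal E(1))$. From now on $\mathcal E$ denotes the restriction to $C$.

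The bundle $\mathcal E$ is stable. Indeed, a line subbundle of degree at least 3 would give three independent sections whose pairwise wedge products vanish on $C$. These three linear forms would be part of a regular sequence defining $C$. But their zero set in $Gr(2,5)$ has codimension 2.

Consider the base-point-free nets
$$\Lambda'=\Lambda_1+\langle p_{15}\rangle,\qquad\Lambda''=\Lambda_2+\Lambda_3=\langle p_{13},p_{15},p_{35}\rangle.$$
Let $\mathcal M'$ and $\mathcal M''$ be the kernels of their evaluation maps to $\mathcal O(1)$. The map $(a_1,a_2,a_3)\mapsto a_2-a_3$ gives an exact sequence
$$0\to\mathcal M'\to\mathcal K\to\mathcal M''\to0.\tag{5}$$

If a base-point-free net is spanned by the pairwise wedge products of three sections of $\mathcal E$, then those sections give an exact sequence $0\to\mathcal E^*\to\mathcal O^3\to\mathcal O(1)\to0$. The sections $v_1,v_3,v_5$ thus show that $\mathcal M''\cong\mathcal E^*$.

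On $C$ write $p_{25}=ap_{24}+cp_{15}$ and $p_{35}=bp_{14}+dp_{15}$, with nonzero constants $a,b,c,d$. Up to sign, the wedge products of the sections $v_2$, $v_5-av_4$ and $bv_1+av_3$ are
$$cp_{15},\qquad ap_{23}-bp_{12},\qquad(b+ad)p_{15}-a^2p_{34}.$$
They form a basis of $\Lambda'$, because $\ell_1$ is generic over the field of definition of $\ell_2,\ell_3$. Hence $\mathcal M'\cong\mathcal E^*$ as well.

**Step 4: the sequence (5) does not split.** Since $H^1(\mathcal E)=0$, we have
$$D:=H^0(\mathcal E(1))\big/\Lambda'H^0(\mathcal E)\ \cong\ H^1(\mathcal M'\otimes\mathcal E)\cong H^1(\operatorname{End}\mathcal E)\ne0.$$
Put $s=p_{35}$ and $t=p_{13}$. Modulo $\Lambda'$, the form $p_{14}$ is a nonzero multiple of $s$, the forms $p_{24},p_{25}$ are nonzero multiples of $t$, and the other five coordinates vanish. So $D$ is spanned by the $sv_j$ and $tv_j$. In $D$, the relations (4) give the following.

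- The triples $125,123,234,345,145$ give $tv_1=tv_2=tv_3=sv_4=sv_5=0$.
- The triple $124$ then gives $sv_2=0$.
- The triples $135,245,134$ show successively that $tv_5$, $tv_4$ and $sv_3$ are multiples of $sv_1$.

Thus $sv_1$ spans $D$, and so
$$p_{35}v_1\notin\Lambda'H^0(\mathcal E).\tag{6}$$

By (4), the tensor $p_{13}\otimes v_5-p_{15}\otimes v_3+p_{35}\otimes v_1$ is a section of $\mathcal M''\otimes\mathcal E$. If (5) split, it would lift to a section $(a_1,a_2,a_3)$ of $\mathcal K\otimes\mathcal E$, with $a_i\in\Lambda_i\otimes H^0(\mathcal E)$. Then $a_3\equiv-p_{35}\otimes v_1$ modulo $p_{15}\otimes H^0(\mathcal E)$. Since $a_1$ and $a_3$ have the same image in $H^0(\mathcal E(1))$, this contradicts (6).

**Step 5: the contradiction.** By Step 3, $\mathcal K$ is semistable of slope $-5/2$. So $\Lambda^2\mathcal K^*\otimes\mathcal O(-1)$ is semistable of degree zero, and $\mathcal N=\mathcal O_{\mathcal G}(1)\otimes\mathcal O_C(-1)$ is nef. By (3) and Lemma 2.5, $\mathcal N$ is semiample.

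The inclusion $\iota:\mathcal E^*\cong\mathcal M'\to\mathcal K$ defines a section of $\mathcal G\to C$ along which $\mathcal N$ is trivial. Hence some $f\in H^0(\mathcal N^m)$, with $m>0$, is nowhere zero along this section.

Regard $f$ as a function on the total space of $\operatorname{Hom}(\mathcal E^*,\mathcal K)$. It satisfies $f(\phi g)=(\det g)^mf(\phi)$ for every endomorphism $g$ of a fibre of $\mathcal E^*$, and $f(\iota)$ is a nonzero constant.

The fibrewise differential of $f$ at $\iota$ has the form $\phi\mapsto\operatorname{tr}(\psi\phi)$ for a bundle map $\psi:\mathcal K\to\mathcal E^*$. Differentiating the identity above at $g=1$ gives $\psi\iota=mf(\iota)\cdot\mathrm{id}$. This splits (5), contradicting Step 4. ∎

**Proof of Theorem B.** The Dynkin diagram of each listed group $G$ contains $A_9$, $B_8$, $C_5$, $D_9$ or $E_7$. Let $G_0\subset G$ be the corresponding simply connected subgroup. Let $H\subset G_0$ be given by Proposition 3.3, 4.1 or 5.1. It is generated by root subgroups, so it is regular in $G$.

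By complete reducibility, the restriction map $k[G]\to k[G_0]$ splits as a map of $G_0$-modules. Hence $k[G]^H$ surjects onto $k[G_0]^H$, and is not finitely generated. ∎

## 6. Almost all regular unipotent subgroups of $SL_n$

The characteristic is now arbitrary. The connected unipotent subgroups of $SL_n$ normalised by the diagonal torus correspond bijectively to the partial orders $P$ on $[n]=\{1,\dots,n\}$, through
$$U_P=I+\operatorname{span}\{E_{ij}:\ i\prec j\}.$$
The poset of $H_n$ has elements $b_1,\dots,b_n,a_1,\dots,a_n$, and its only relations are $b_i\prec a_j$ for $i\ne j$. Call it the *$n$-crown*.

A subset $P'\subset P$ is *convex* if $x\prec y\prec z$ and $x,z\in P'$ imply $y\in P'$.

**Lemma 6.1.** *If $U_P$ is Grosshans and $P'\subset P$ is convex, then $U_{P'}$ is Grosshans in $SL_m$, where $m=|P'|$.*

*Proof.* Let $J$ be the set of elements outside $P'$ that lie below some element of $P'$. By convexity, both $J$ and $J\cup P'$ are closed downwards. The algebra
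$$\mathcal B=\operatorname{Sym}\bigl((\Lambda^{|J|+1}k^n)^{\oplus m}\bigr)^{U_P}$$
is finitely generated.

Give $e_i$ weight 2 for $i\in J$, weight 1 for $i\in P'$, and weight 0 otherwise. The highest weight in $\Lambda^{|J|+1}k^n$ is $2|J|+1$. Its weight space is $e_J\wedge k^{P'}$, where $e_J=\bigwedge_{j\in J}e_j$. The group $U_P$ acts on this space through its quotient $U_{P'}$.

Grade $\mathcal B$ by $(2|J|+1)\cdot\text{degree}-\text{weight}$. This grading is nonnegative, so its degree-zero part is finitely generated. That part is
$$\operatorname{Sym}\bigl((k^{P'})^{\oplus m}\bigr)^{U_{P'}}=k[\mathrm{Mat}_m]^{U_{P'}}.$$
Inverting the determinant gives $k[GL_m]^{U_{P'}}$, which is a Laurent polynomial ring over $k[SL_m]^{U_{P'}}$. So the latter is finitely generated. ∎

**Proof of Theorem C.** The posets of height at most two on a fixed balanced bipartition of $[n]$ give the lower bound $2^{\lfloor n^2/4\rfloor}$.

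Call a poset *good* if it has no convex subset isomorphic to the 5-crown. By Theorem A(1) and Lemma 6.1, it suffices to bound the number of good posets. We use two standard results.

- *Kővári–Sós–Turán* [KST]: a subset of $[n]\times[n]$ containing no $5\times5$ product set has $O(n^{9/5})$ elements.
- *Sauer–Shelah* [Sa]: a family of subsets of an $N$-element set which shatters no set of size greater than $d$ has at most $(N+1)^d$ members. Here a family *shatters* $Z$ if every subset of $Z$ is the intersection of $Z$ with a member.

We encode a good poset in stages. Put $h=\lceil n^{1/10}\rceil$, and choose a maximal family of disjoint chains with $h$ elements each. The remaining elements contain no such chain. So they split into fewer than $h$ antichains, which we call layers, numbered so that $x\prec y$ forces $x$ to lie in a lower layer than $y$.

First record the chains and the layers. There are $2^{O(n\log n)}$ possibilities. Next, for each element and each chain, record how many members of the chain lie below the element and how many lie above it. There are at most
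$$(h+1)^{2n^2/h}=2^{O(n^{19/10}\log n)}$$
possibilities. These data determine all relations involving a chain element.

Now, for $d=1,\dots,h$ in turn, record which pairs $(x,y)$ satisfy $x\prec y$, among those with $y$ exactly $d$ layers above $x$. At stage $d$, the earlier data already determine whether some $z$ satisfies $x\prec z\prec y$. If so, then $x\prec y$. If not, call the pair *free*.

Let $\mathcal F$ be the family of sets of comparable free pairs, taken over all good posets consistent with the earlier data. Suppose that $\mathcal F$ shatters a set $X\times Y$ of free pairs with $|X|=|Y|=5$. Each of $X$ and $Y$ lies in a single layer. So some good poset induces a 5-crown on $X\cup Y$. This subset is convex because all its pairs are free, a contradiction.

Hence every shattered set has $O(n^{9/5})$ elements, and $|\mathcal F|\le2^{O(n^{9/5}\log n)}$. Multiplying over the $h$ stages gives the bound $2^{O(n^{19/10}\log n)}$. ∎

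## 7. The threshold for $H_n$

**Proof of Theorem A(2).** The $m$-crown is a convex subset of the $n$-crown for $m\le n$. By Lemma 6.1 and Theorem A(1), it remains to show that $H_4\subset SL_8$ is Grosshans. We may work over $\mathbb C$.

Use §2.1 with the middle simple root $\alpha$, so that $M=SL_4\times SL_4$ and $\dim W=4$. Let $F$ be the full flag variety of $M$, of dimension 12. The formula $\varphi=(x_1y_1,\dots,x_4y_4)$ defines a section of $L\otimes W$ on $F$, where $L$ is the pullback of $\mathcal O(1,1)$ from $\mathbb P^3\times\mathbb P^3$. Its zero set has codimension 4. Let $F^\circ$ be the complement.

Let $Z$ be the five-dimensional variety of flags $\langle w\rangle\subset\ell\subset W$ with $\dim\ell=2$. Let $\eta$ and $\sigma$ be the hyperplane classes pulled back from $\mathbb P^3$ and $Gr(2,W)$. Define
$$X=\{\varphi\in\ell\}\subset F\times Z,$$
the zero scheme of a section of $L\otimes W/\ell$.

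*Singularities.* Up to smooth morphisms and a permutation of indices, $X$ is locally the complete intersection
$$x_1y_1=ax_3y_3+bx_4y_4,\qquad x_2y_2=cx_3y_3+dx_4y_4$$
in $\mathbb A^{12}$. Its section by $b=c=0$ is a product of two normal toric hypersurfaces, and so has rational singularities.

The total space of a flat deformation of a rational singularity over a smooth base has rational singularities [El]. So the complete intersection has rational singularities near the origin. It is quasi-homogeneous with positive weights, so it has them everywhere. Thus $X$ is normal and Gorenstein of pure dimension 15, with canonical singularities.

*The Cox ring.* Over $F^\circ$, the variety $X$ is the blow-up of $F^\circ\times\mathbb P^3$ along the graph of $[\varphi]$. The rest of $X$ has dimension 13. Hence $X$ is irreducible, and
$$\operatorname{Cl}X=\operatorname{Pic}F\oplus\mathbb Z\eta\oplus\mathbb ZE,$$
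where $E=L+\eta-\sigma$ is the exceptional class. In particular $X$ is locally factorial.

A section of the class $\lambda+d\eta-(d-j)E$ is an element of $V_M(\lambda)\otimes\mathbb C[W]_d$ vanishing to order at least $d-j$ along the graph. Equivalently, it has degree at most $j$ in the direction $\varphi$. Summing over $\lambda,d,j$ and using Proposition 2.1, we get
$$\operatorname{Cox}(X)=R^{H_4}.$$

*Positivity.* We have $-K_Z=2\eta+3\sigma$ and $c_1(L\otimes W/\ell)=2L+\sigma$. Adjunction gives
$$-K_X=(-K_F-2L)+2\eta+2\sigma.$$
Let $F\to F'$ forget the one-dimensional subspaces $\langle x\rangle$ and $\langle y\rangle$ of the two flags. Since $-K_F$ is twice the sum of the fundamental weights, $-K_X$ is the pullback of an ample class under $X\to F'\times Z$.

Each fibre of this map is cut out of $\mathbb P^1\times\mathbb P^1$ by two forms of bidegree $(1,1)$, and so is nonempty. Both varieties have dimension 15, so the map is generically finite. Therefore $-K_X$ is nef and big, and $X$ is log Fano.

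A $\mathbb Q$-factorial log Fano variety has a finitely generated Cox ring [BCHM, Corollary 1.3.2]. Hence $R^{H_4}$ is finitely generated, and $H_4$ is Grosshans. ∎
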